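\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\HH}{HH}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
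\newtheorem{fact}[theorem]{Fact}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Bondal--Orlov conjecture for threefolds in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $K$-equivalent regular projective threefolds over an arbitrary field, or over an excellent Dedekind domain, have equivalent derived categories. There is no restriction on the characteristic or on the residue fields.

We show that every such $K$-equivalence is a composition of flops of irreducible curves between regular algebraic spaces, and that each flop induces a derived equivalence. The proof uses neither the minimal model program nor a classification of singularities.

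As applications, we prove Van den Bergh's conjecture on commutative and noncommutative crepant resolutions in dimension three over the same bases, and we show that $K$-equivalent smooth projective threefolds have the same Hodge numbers in every characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $B$ be the spectrum of a field or of an excellent Dedekind domain. By a \emph{threefold} we mean an integral separated algebraic space of finite type over $B$, of dimension three. This includes three-dimensional varieties over a field, and models of surfaces over rings of integers.

Two regular threefolds $X$ and $X'$ are \textbf{$K$-equivalent} if there exist a normal threefold $W$ and proper birational $B$-morphisms
\begin{equation}\label{E:roof}
X\xleftarrow{\ p\ } W\xrightarrow{\ q\ } X'
\end{equation}
such that $p^*K_X\sim_{\QQ}q^*K_{X'}$. The basic examples are the two sides of a flop, two crepant resolutions of one singularity, and two birational minimal models.

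Bondal and Orlov \cite{BO1,BO2} conjectured that flops preserve the bounded derived category of coherent sheaves, and Kawamata \cite{Kaw} conjectured the same for all $K$-equivalences of smooth projective varieties. In this paper we prove these conjectures in dimension three over every base $B$ as above.

\subsection*{History}

Over the complex numbers, the three-dimensional case is a theorem of Bridgeland \cite{Bri}, who adapted the method of Bridgeland--King--Reid \cite{BKR}. It was extended to terminal threefolds by Chen \cite{Che} and Kawamata \cite{Kaw}. Van den Bergh \cite{VdB1} gave a second proof using tilting bundles. This led him to define noncommutative crepant resolutions, to conjecture that all crepant resolutions, commutative or not, are derived equivalent, and to prove this for terminal threefold singularities in characteristic zero \cite{VdB2}. The purely noncommutative part of his conjecture is known in dimension three in any characteristic, by work of Iyama--Reiten \cite{IR} and Iyama--Wemyss \cite{IW1}.

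In characteristic zero, a $K$-equivalence is decomposed into flops using the minimal model program, and the flops are understood through the classification of terminal singularities (see \cite{Kol1}). The minimal model program for threefolds has been established in characteristic $p>3$ \cite{HX,Bir,HW} and in mixed characteristic with residue characteristics $p>5$ \cite{BMP}; see \cite{TY} for semistable families. Tanaka \cite{Tan} proved that flops of smooth threefolds over an algebraically closed field of positive characteristic are smooth, by analysing elliptic surface singularities over imperfect fields. Flops between models of K3 surfaces over a discrete valuation ring were constructed by Liedtke--Matsumoto \cite{LM}.

\subsection*{Our results}

Our main result is the following.

\begin{theoremalpha}\label{T:A}(see Corollary \ref{C:DK})
Let $X$ and $X'$ be $K$-equivalent regular threefolds, at least one of which is quasi-projective over $B$. Then there is a $B$-linear equivalence
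$$\Db(X)\cong \Db(X').$$
\end{theoremalpha}

Over an algebraically closed field of characteristic $p>3$, one can approach Theorem \ref{T:A} by combining the results recalled above. To our knowledge it was open in characteristics $2$ and $3$, over imperfect fields, and in mixed characteristic.

Theorem \ref{T:A} follows from a description of the birational geometry of regular threefolds. Flopping contractions and flops are recalled in Definition \ref{D:flop}.

\begin{theoremalpha}\label{T:B}(see Theorems \ref{T:flop} and \ref{T:factor})
\begin{enumerate}
\item \label{T:B1} Every flopping contraction of a regular threefold $X$ has a flop $X^+$. The threefold $X^+$ is regular, and $\Db(X)\cong\Db(X^+)$.
\item \label{T:B2} Under the assumptions of Theorem \ref{T:A}, the threefolds $X$ and $X'$ are connected by finitely many flops of irreducible curves.
\end{enumerate}
\end{theoremalpha}

The proof has three ingredients. The first is to flop one curve at a time, giving up the projectivity of the intermediate models, as Koll\'ar \cite{Kol1} does with analytic flops. Artin's contraction theorem \cite{Art} then takes the place of the cone and basepoint-free theorems.

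The second is a vanishing theorem for small contractions of regular threefolds (Lemma \ref{L:vanishing}). We deduce it from Bhatt's vanishing theorem up to finite covers \cite{Bha}, in the manner of \cite{BMP,TY}. It makes the tilting bundle of \cite{VdB1} available.

The third is to construct the flop as the blow-up of the module of sections of that bundle. In characteristic zero, flops were described as blow-ups of modules in \cite{CM,GI}. To show that the blow-up is regular we follow \cite{BKR} and \cite[Sec.~6]{VdB2}, and use the regularity criterion of \cite{BI}. Those arguments estimate the dimension of a support in a product over the ground field. We replace that step with the computation of a determinant, which needs no ground field.

The third ingredient applies to every noncommutative crepant resolution given by a module with a free summand. Together with results of Iyama--Wemyss, it yields Van den Bergh's conjecture.

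\begin{theoremalpha}\label{T:C}(see Corollary \ref{C:VdB})
Let $R$ be a normal Gorenstein domain of finite type over $B$ whose maximal ideals all have height three.
\begin{enumerate}
\item If $R$ has a noncommutative crepant resolution, then $\Spec R$ has a projective crepant resolution.
\item If $\Spec R$ has a projective crepant resolution, then all crepant resolutions of $R$, commutative or noncommutative, are derived equivalent.
\end{enumerate}
\end{theoremalpha}

We also obtain the following invariance statements.

\begin{corollaryalpha}\label{C:D}(see Corollaries \ref{C:minimal} and \ref{C:Hodge})
\begin{enumerate}
\item Birational regular threefolds that are projective over $B$ and have nef canonical class are derived equivalent. In particular, birational Calabi--Yau threefolds over any field are derived equivalent.
\item \label{C:D2} $K$-equivalent smooth projective threefolds over an algebraically closed field have the same Hodge numbers.
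\end{enumerate}
\end{corollaryalpha}

Part \eqref{C:D2} answers, in dimension three, a question of de Fernex and Mere. See Annala--Satriano--Sundbo \cite{ASS} for the question and for a conditional answer in all dimensions.

\subsection*{Open questions}

\begin{enumerate}
\item Do the results of \cite{Che,Kaw} on terminal threefolds hold in small characteristics? Our proof uses regularity in Lemma \ref{L:vanishing} and to obtain an algebra of finite global dimension.
\item Over the complex numbers, the formal neighbourhoods of a flopping curve and of the flopped curve are isomorphic \cite{Kol1}. Does this hold for every flop in Theorem \ref{T:B}?
\end{enumerate}

\subsection*{Outline of the paper}

Section \ref{Sec:K} collects what we need on discrepancies. In Section \ref{Sec:NCCR} we construct a crepant resolution from a noncommutative one (Theorem \ref{T:blowup}). In Section \ref{Sec:flops} we construct flops and their equivalences (Theorem \ref{T:flop}). In Section \ref{Sec:factor} we decompose $K$-equivalences into flops (Theorem \ref{T:factor}). The applications are in Section \ref{Sec:appl}.

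\section*{Notation}

If the threefolds under consideration lie over the generic point of $B$, we replace $B$ by that point. A \emph{curve} is an integral closed subspace of dimension one that is proper over the residue field of a point of $B$.

Suppose that a curve $C$ in a threefold lies in a closed subset of codimension at least two. Then $C$ is a component of that subset and has codimension two, and the threefold has dimension three at each closed point of $C$. Moreover, $C$ lies over a closed point of $B$: when $B$ is not a point, the generic fibre of the threefold has dimension at most two.

Canonical sheaves are defined by the dualizing complex pulled back from $B$. A proper birational morphism is \emph{small} if its exceptional locus has codimension at least two. A \emph{crepant resolution} of a normal Gorenstein domain $R$ is a proper birational morphism $\pi\colon Y\to\Spec R$, with $Y$ a regular algebraic space, such that $\pi^!R\cong\O_Y$. Equivalently, $\omega_Y\cong\pi^*\omega_R$.

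We write $\Db(X)$ for the derived category of complexes with bounded coherent cohomology, with its standard dg enhancement. For $X$ regular it equals the category $\Perf(X)$ of perfect complexes. For a noetherian ring $\Lambda$, we write $\Db(\Lambda)$ for the bounded derived category of finitely generated left modules. The skyscraper sheaf of the residue field at a closed point $y$ is $\O_y$.

\section{Discrepancies and $K$-equivalence}\label{Sec:K}

In this section we recall two standard facts and their consequences for $K$-equivalence. Both facts pass from schemes to algebraic spaces by \'etale localization on the target and Chow's lemma.

\begin{fact}\label{F:neg}(Negativity lemma; \cite[Lemma 3.39]{KM}, \cite[Sec.~2]{BMP})
Let $f\colon W\to Z$ be a proper birational morphism of normal threefolds. Let $G$ be a Cartier divisor on $W$ such that $-G$ is $f$-nef and $f_*G\geq0$. Then $G\geq 0$, and each fibre of $f$ is either contained in $\Supp G$ or disjoint from it.
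\end{fact}

For a point $\eta$ of codimension two in a regular threefold, let $\ord_\eta$ be the valuation given by the order of vanishing at $\eta$.

\begin{fact}\label{F:disc}(see \cite[Sec.~2.1]{Kol2})
Let $X$ be a regular threefold. Every exceptional divisorial valuation over $X$ has discrepancy at least $1$. Those of discrepancy $1$ are exactly the valuations $\ord_\eta$, with $\eta$ of codimension two.
\end{fact}

Indeed, a divisorial valuation is reached by repeatedly blowing up the generic point of its centre, and a centre of codimension $c$ contributes at least $c-1$ to the discrepancy.

\begin{lemma}\label{L:Keq}
Let $X,X'$ be regular threefolds and let $p,q$ be proper birational morphisms as in \eqref{E:roof}, with $W$ normal. Assume that $q^*K_{X'}$ is $p$-nef and that $p^*K_X$ is $q$-nef. Then $p^*K_X=q^*K_{X'}$ for compatible choices of canonical divisors. In particular, every divisorial valuation has the same discrepancy over $X$ and over $X'$, and $X\dashrightarrow X'$ is an isomorphism in codimension one.
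\end{lemma}

Note that the assumption holds for a $K$-equivalence.

\begin{proof}
Write $K_W=p^*K_X+E=q^*K_{X'}+E'$, where $K_X=p_*K_W$ and $K_{X'}=q_*K_W$. By Fact \ref{F:disc}, the divisors $E$ and $E'$ are effective, and their components are exactly the exceptional divisors of $p$ and of $q$, respectively. Put $G=p^*K_X-q^*K_{X'}=E'-E$. Then $-G$ is $p$-nef and $p_*G=p_*E'\geq0$, so $G\geq0$ by Fact \ref{F:neg}. By symmetry $G\leq 0$. Hence $E=E'$, and $p$ and $q$ contract the same divisors.
\end{proof}

\section{From noncommutative to commutative crepant resolutions}\label{Sec:NCCR}

In this section $R$ is a normal Gorenstein domain of dimension three and of finite type over $B$.

\begin{definition}(\cite{VdB2})
A \emph{noncommutative crepant resolution} (NCCR) of $R$ is an algebra $\Lambda=\End_R(T)$, with $T$ a nonzero finitely generated reflexive $R$-module, such that $\Lambda$ is maximal Cohen--Macaulay over $R$ and every finitely generated $\Lambda$-module has finite projective dimension.
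\end{definition}

Let $\Lambda$ be an NCCR. The trace pairing gives an isomorphism of bimodules $\Lambda\cong\Hom_R(\Lambda,R)=\RHom_R(\Lambda,R)$, since both sides are reflexive and $T$ is locally free in codimension one. Hence there are natural isomorphisms
\begin{equation}\label{E:CY}
\RHom_\Lambda(K,K')\cong\RHom_R(\RHom_\Lambda(K',K),R)\qquad\text{for }K,K'\in\Db(\Lambda).
\end{equation}
Let $V,V'$ be modules of finite length supported at a maximal ideal $\m\subset R$ of height $d$. By local duality, \eqref{E:CY} gives
\begin{equation}\label{E:CYfl}
\Ext^i_\Lambda(V,V')\cong\Ext^{d-i}_\Lambda(V',V)^*,
\end{equation}
where $(-)^*$ is the Matlis dual. In particular, $V$ has projective dimension at most $d$.

\begin{definition}
Let $T$ be a reflexive $R$-module of rank $r$. The \emph{blow-up of $T$} is the closure $\pi\colon Y\to\Spec R$ of the generic fibre in the Grassmannian of locally free quotients of $T$ of rank $r$, with its reduced structure.
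\end{definition}

The scheme $Y$ is integral. The morphism $\pi$ is projective, and it is an isomorphism over the locus where $T$ is locally free. The tautological quotient bundle is $\E=\pi^*T/\text{torsion}$. It carries a left action of $\End_R(T)$, and $\det\E$ is $\pi$-ample.

We will use the following form of the intersection theorem.

\begin{fact}\label{F:BI}(Bridgeland--Iyengar \cite{BI})
Let $A$ be a noetherian local ring of dimension $d\leq3$ with residue field $\kappa$. Let $Q$ be a complex of finite free $A$-modules in degrees $[-d,0]$, with cohomology of finite length and $H^0(Q)\cong\kappa$. Then $A$ is regular and $H^i(Q)=0$ for $i\neq0$.
\end{fact}

\begin{theorem}\label{T:blowup}
Let $\Lambda=\End_R(T)$ be an NCCR such that $R$ is a direct summand of $T$. Then the blow-up $\pi\colon Y\to\Spec R$ of $T$ is a crepant resolution, and the functors
$$
\Phi=R\Gamma(Y,\E\otimes-)\qquad\text{and}\qquad\Psi=\E^\vee\otimes^L_\Lambda-
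$$
are inverse equivalences between $\Db(Y)$ and $\Db(\Lambda)$.
\end{theorem}

Over an algebraically closed field of characteristic zero, this is a case of \cite[Thm.~6.3.1]{VdB2}.

\begin{proof}
The functor $\Psi$ is left adjoint to $\Phi$ and takes values in perfect complexes. Let $e\in\Lambda$ be the projector onto the summand $R$. Then $T\cong\Lambda e$ and $e\E=\O_Y$. For a closed point $y\in Y$, put
$$V_y=\Phi(\O_y)=\E\otimes\kappa(y)\qquad\text{and}\qquad Q_y=\Psi(V_y).$$
Fix $y$. Let $\m$ be the maximal ideal $\pi(y)$ and let $d\leq3$ be its height. By the dimension formula, $\dim\O_{Y,y}=d$. The complex $Q_y$ is supported on $\pi^{-1}(\m)$.

\smallskip
\underline{Step I:} $H^0(Q_y)\cong\O_y$.

On $Y\times_RY$, let $\E_1,\E_2$ be the two pull-backs of $\E$, and let $\mathcal K$ be the kernel of $T\otimes\O\to\E_2$. Since $T\cong\Lambda e$, we have
$$\E_1^\vee\otimes_{\Lambda\otimes\O}(T\otimes\O)=\E_1^\vee e=\O.$$
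This isomorphism sends $\varphi\otimes t$ to the value of $\varphi$ on the image of $t$ in $\E_1$. By right exactness, $\E_1^\vee\otimes_{\Lambda\otimes\O}\E_2$ is the structure sheaf of the zero scheme of $\mathcal K\to\E_1$. This zero scheme is the locus where the two quotients of $T$ agree, which is the diagonal. Restricting to $Y\times_R\Spec\kappa(y)$ and pushing forward to $Y$, we get $\E^\vee\otimes_\Lambda V_y\cong\O_y$.

\smallskip
\underline{Step II:} $Q_y$ is supported at $y$.

For this step we localize $R$ at $\m$. Let $y'\neq y$ be a closed point of $Y$. By adjunction,
$$\Ext^i_Y(Q_y,\O_{y'})=\Ext^i_\Lambda(V_y,V_{y'}).$$
By Step I this group vanishes for $i\leq 0$. Exchanging $y$ and $y'$ and using \eqref{E:CYfl}, it also vanishes for $i\geq d$. Every point of $\pi^{-1}(\m)\smallsetminus\{y\}$ specializes to some such $y'$. Therefore, locally on $Y\smallsetminus\{y\}$, the complex $Q_y$ is represented by finite free modules in degrees $[-d+1,-1]$. It is also exact at the generic point of $Y$. If $d\leq2$, it follows that $Q_y$ vanishes on $Y\smallsetminus\{y\}$.

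Assume that $d=3$. Then $Q_y$ is given locally on $Y\smallsetminus\{y\}$ by a square matrix. The determinants of these matrices define a section $s$ of $(\det Q_y)^{-1}$ over $Y\smallsetminus\{y\}$, whose zero set is $\Supp Q_y\smallsetminus\{y\}$.

We claim that $\det Q_y$ is trivial. Let $S$ be a simple $\Lambda$-module. A finite projective resolution of $S$ represents $\RHom_\Lambda(S,\E)$ by a bounded complex of vector bundles on $Y$. This complex is generically exact, so the alternating sum of its ranks is zero. Its fibre at $y$ computes $\RHom_\Lambda(S,V_y)$. Using \eqref{E:CYfl}, we obtain
$$
\sum_i(-1)^i\operatorname{length}_R\Ext^i_\Lambda(V_y,S)=0.
$$
Let $P_\bullet\to V_y$ be a finite projective resolution, and let $P_{\rm ev}$ and $P_{\rm odd}$ be the sums of its even and of its odd terms. The displayed equality says that $\Hom_\Lambda(P_{\rm ev},S)$ and $\Hom_\Lambda(P_{\rm odd},S)$ have the same length, for every simple $S$. The ring $\Lambda$ is now semilocal, so $P_{\rm ev}$ and $P_{\rm odd}$ are isomorphic modulo its radical. By Nakayama's lemma they are isomorphic. Since $Q_y=\E^\vee\otimes_\Lambda P_\bullet$, the claim follows.

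Thus $s$ is a regular function on $Y\smallsetminus\{y\}$ that is invertible outside $\pi^{-1}(\m)$. The morphism $\pi$ is an isomorphism over the points of codimension at most one, and $R$ is normal. Hence $s$, as a rational function, is a unit of $R$. As $Y$ is integral, $s$ vanishes nowhere.

\smallskip
\underline{Step III:} $Y$ is regular and $\Phi$ is fully faithful.

Since $V_y$ has projective dimension at most $d$, Steps I and II allow us to apply Fact \ref{F:BI}. We find that $\O_{Y,y}$ is regular and that $Q_y\cong\O_y$. This holds for every closed point, so $Y$ is regular and $\omega_\pi=\pi^!R$ is a line bundle. By \eqref{E:CY} and Grothendieck duality,
$$
\RHom_\Lambda(\Phi\F,K)\cong\RHom_R(\RHom_Y(\Psi K,\F),R)\cong\RHom_Y(\F,\Psi K\otimes\omega_\pi).
$$
Hence $\Psi^!=\Psi(-)\otimes\omega_\pi$ is right adjoint to $\Phi$.

The counit $\Psi\Phi\O_y\to\O_y$ is a nonzero map between two copies of $\O_y$, so it is an isomorphism. Therefore, for every $\F\in\Db(Y)$, the unit $\F\to\Psi^!\Phi\F$ induces isomorphisms
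$$
\RHom_Y(\O_y,\F)\cong\RHom_\Lambda(\Phi\O_y,\Phi\F)\cong\RHom_Y(\O_y,\Psi^!\Phi\F).
$$
The cone of the unit is a bounded coherent complex which is right orthogonal to every $\O_y$, so it vanishes.

\smallskip
\underline{Step IV:} $\Phi$ is an equivalence and $\pi$ is crepant.

Complete the unit of the other adjunction to a triangle $K\to\Lambda\to\Phi\Psi\Lambda$. By Step III we have $\Psi K=0$, and hence $\Psi^!K=0$. So $K$ is orthogonal on both sides to the image of $\Phi$. It follows that $\Lambda\cong K\oplus\Phi\Psi\Lambda$ and that the corresponding idempotent of $\Lambda$ is central. The centre of $\Lambda$ is the domain $R$, and $\Phi\Psi\Lambda=\Phi(\E^\vee)\neq0$. Hence $K=0$. The image of $\Phi$ is then a thick subcategory containing $\Lambda$, so $\Phi$ is an equivalence.

Finally, $\Psi$ and $\Psi^!$ are both inverse to $\Phi$. Evaluating them on $\Lambda e$ gives $\O_Y\cong\omega_\pi$.
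\end{proof}

\section{Flops of regular threefolds}\label{Sec:flops}

In this section we prove Theorem \ref{T:B}\eqref{T:B1}.

\begin{definition}\label{D:flop}
Let $X$ be a regular threefold with a line bundle $H$. An \emph{$H$-flopping contraction} is a small proper birational morphism $\pi\colon X\to Z$ onto a normal threefold, such that $K_X$ has degree zero on all contracted curves and $H^{-1}$ is $\pi$-ample.

Its \emph{flop} is a small proper birational morphism $\pi^+\colon X^+\to Z$, with $X^+$ normal, such that the strict transform $H^+$ of $H$ is $\QQ$-Cartier and $\pi^+$-ample.
\end{definition}

The exceptional locus of $\pi$ is a finite union of curves, which are mapped to closed points. We denote by $U\subset Z$ the complement of these points.

\begin{fact}\label{F:VdB}(Van den Bergh \cite[Sec.~3.2]{VdB1})
Let $\pi\colon Y\to\Spec R$ be a projective morphism of integral noetherian schemes with fibres of dimension at most one, such that $R\pi_*\O_Y=R$. Let $L$ be an ample and globally generated line bundle on $Y$, and let
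$$0\to\O_Y^{\oplus a}\to\M\to L\to0$$
be the extension defined by a set of generators of $H^1(Y,L^{-1})$. Put $\G=\O_Y\oplus\M^\vee$. Then $\Ext^i_Y(\G,\G)=0$ for $i>0$, and $R\Gamma(Y,\G\otimes-)$ is an equivalence $\Db(Y)\to\Db(\End_Y\G)$.
\end{fact}

\begin{theorem}\label{T:flop}
Let $\pi\colon X\to Z$ be an $H$-flopping contraction of a regular threefold.
\begin{enumerate}
\item The flop $\pi^+\colon X^+\to Z$ exists, it is an isomorphism over $U$, and $X^+$ is regular.
\item \label{T:flop2} The threefold $Z$ is Gorenstein, $\omega_X\cong\pi^*\omega_Z$ and $R\pi_*\O_X=\O_Z$. The same formulas hold for $\pi^+$.
\item There is a $\Gamma(X,\O_X)$-linear equivalence $\Db(X)\cong\Db(X^+)$ which commutes with restriction to $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z\in Z\smallsetminus U$. Choose a connected affine \'etale neighbourhood $\Spec R\to Z$ of $z$ in which $Z\smallsetminus U$ has a single preimage, with the same residue field as $z$. We call this point $z$ again. Put $U'=\Spec R\smallsetminus\{z\}$ and $Y=X\times_Z\Spec R$. Since $H^{-1}$ is relatively ample, $Y$ is a projective $R$-scheme. By Lemma \ref{L:Gor} below, after shrinking $\Spec R$ we may assume that
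\begin{equation}\label{E:local}
R\text{ is Gorenstein},\qquad R\pi_*\O_Y=R,\qquad\pi^!R\cong\O_Y.
\end{equation}

\smallskip
\underline{Step I:} An NCCR of $R$.

Choose $m>0$ such that $L=H^{-m}$ is globally generated on $Y$, and let $\G$ be the bundle of Fact \ref{F:VdB}. Note that $\det\G\cong H^m$. Put $T=\Gamma(Y,\G)$. Since $\pi$ is small, $T$ is reflexive and $\Lambda=\End_Y(\G)$ equals $\End_R(T)$. The module $T$ has $R$ as a direct summand.

By Grothendieck duality and \eqref{E:local}, the complex $\RHom_R(\Lambda,R)\cong\RHom_Y(\G,\G)$ is concentrated in degree zero. Hence $\Lambda$ is maximal Cohen--Macaulay. The equivalence of Fact \ref{F:VdB} takes the tilting bundle $\G^\vee$ to $\Lambda$, so it takes perfect complexes to perfect complexes. As $Y$ is regular, every finitely generated $\Lambda$-module has finite projective dimension. Thus $\Lambda$ is an NCCR.

\smallskip
\underline{Step II:} The local flop.

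Let $Y^+\to\Spec R$ be the blow-up of $T$, with tautological bundle $\E$. It is an isomorphism over $U'$, and $\E|_{U'}=\G|_{U'}$ compatibly with the action of $\Lambda$. By Theorem \ref{T:blowup}, $Y^+$ is a crepant resolution. Hence $Y$ and $Y^+$ are $K$-equivalent, and $Y^+\to\Spec R$ is small by Lemma \ref{L:Keq}. The ample line bundle $\det\E$ is the strict transform of $H^m$. Therefore $Y^+$ is the flop of $Y$, and
\begin{equation}\label{E:Proj}
Y^+=\Proj\bigoplus_{n\geq0}\Gamma(Y^+,(\det\E)^n)=\Proj\bigoplus_{n\geq0}\Gamma(Y,H^{mn}).
\end{equation}

By Fact \ref{F:VdB} and Theorem \ref{T:blowup}, we have an $R$-linear equivalence
\begin{equation}\label{E:Theta}
\Theta\colon\Perf(Y)\to\Perf(Y^+),\qquad\F\mapsto\E^\vee\otimes^L_\Lambda R\Gamma(Y,\G\otimes\F).
\end{equation}
Over $U'$, the algebra $\Lambda$ is the sheaf of endomorphisms of the vector bundle $\G|_{U'}$. So the evaluation map gives a natural isomorphism $\Theta(\F)|_{U'}\cong\F|_{U'}$.

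\smallskip
\underline{Step III:} Gluing.

Choose the same $m$ for all $z$. The graded ring in \eqref{E:Proj} is the section ring of an ample line bundle. Hence the $\O_Z$-algebra $\bigoplus_{n\geq 0}\pi_*H^{mn}$ is of finite type, as this can be checked \'etale locally. Its relative $\Proj$ is the flop $X^+$, and it is regular by Step II. Part \eqref{T:flop2} follows from Lemma \ref{L:Gor}, applied to $\pi$ and to $\pi^+$.

Now let $Y$, $Y^+$ and $U'$ denote the disjoint unions of the corresponding schemes over all $z$. The open immersion $U\to X$ and the \'etale morphism $Y\to X$ form an elementary Nisnevich square, and similarly for $X^+$. Perfect complexes satisfy descent for such squares (see \cite{HR}). Thus we have homotopy fibre products of dg categories
$$
\Perf(X)\cong\Perf(U)\times_{\Perf(U')}\Perf(Y),\qquad
\Perf(X^+)\cong\Perf(U)\times_{\Perf(U')}\Perf(Y^+).
$$
The identity of $\Perf(U)$ and the functor $\Theta$ induce the required equivalence.
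\end{proof}

It remains to prove \eqref{E:local}. For the rest of this section, $(R,\m)$ is a normal local domain of dimension three, essentially of finite type over $B$, and $\pi\colon Y\to\Spec R$ is a small projective birational morphism with $Y$ regular. We assume that the closed fibre $C$ has dimension one. Note that $H^2(Y,-)$ vanishes on coherent sheaves, so that $H^1(Y,-)$ is right exact.

\begin{fact}\label{F:Bhatt}(\cite{Bha}, \cite[Prop.~3.6]{BMP})
Let $(A,\mathfrak n)$ be an excellent local ring of positive residue characteristic. Let $V$ be an integral proper $A$-scheme with an ample line bundle $L$. For $i<\dim V$, every class in $H^i(R\Gamma_{\mathfrak n}R\Gamma(V,L^{-1}))$ is killed by pull-back along some finite surjective morphism $V'\to V$ with $V'$ integral.
\end{fact}

\begin{lemma}\label{L:vanishing}
If $N$ is a $\pi$-nef line bundle on $Y$, then $H^1(Y,\omega_Y\otimes N)=0$.
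\end{lemma}

\begin{proof}
Since $\pi$ is birational, $N$ is $\pi$-nef and $\pi$-big. If $R/\m$ has characteristic zero, the statement is therefore the relative Kawamata--Viehweg vanishing theorem, which holds for excellent $\QQ$-schemes by \cite{Mur}. Assume that $R/\m$ has positive characteristic.

By Grothendieck duality and local duality, it is enough to show that $H^2_C(Y,N^{-1})=0$. Suppose that $\xi$ is a nonzero element of this group. The scheme $Y$ has depth three at its closed points, so $H^2_\Sigma(Y,N^{-1})=0$ for every finite set $\Sigma$ of closed points. Hence there is a generic point $\eta$ of $C$ at which $\xi$ has nonzero image
$$\xi_\eta\in H^2_\eta(\O_{Y,\eta}),$$
where we have trivialized $N$ at $\eta$. The local ring $\O_{Y,\eta}$ is regular of dimension two. Let $u,v$ generate its maximal ideal.

As $\pi$ is birational onto an affine scheme, every line bundle on $Y$ has a nonzero section. So there is an effective Cartier divisor $D$ such that $-D$ is ample. Choose local equations for $D$ on a finite open cover, and let $f$ be one that is defined at $\eta$. Fix an integer $n>\ord_\eta(f)$.

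Let $g\colon Y_1\to Y$ be the normalization of $Y$ in a finite field extension containing $n$-th roots of all these equations. The roots define an effective Cartier divisor $D_1$ with $nD_1=g^*D$. The line bundle $L=g^*N(-D_1)$ is ample. Pull-back by $g$, followed by multiplication by the section of $D_1$, gives a map
$$H^2_C(Y,N^{-1})\to H^2_{g^{-1}(C)}(Y_1,L^{-1}).$$
By Fact \ref{F:Bhatt}, the image of $\xi$ dies on a finite cover $Y_2\to Y_1$, which we may take to be normal.

Let $S$ be the integral closure of $\O_{Y,\eta}$ in the function field of $Y_2$. Localizing at $\eta$, we find that $f^{1/n}\xi_\eta=0$ in $H^2_{(u,v)}(S)$. Some multiple of $\xi_\eta$ is the generator $[1/uv]$ of the socle of $H^2_\eta(\O_{Y,\eta})$, so $f^{1/n}[1/uv]=0$ as well. The ring $S$ is normal of dimension two, hence Cohen--Macaulay, and $u,v$ is a regular sequence in it. Therefore
$$f^{1/n}\in(u,v)S.$$
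Extend $\ord_\eta$ to a valuation of the fraction field of $S$. It is nonnegative on $S$ and takes the value $1$ on $u$ and $v$. We get $\ord_\eta(f)/n\geq1$, contradicting the choice of $n$.
\end{proof}

\begin{lemma}\label{L:Gor}
Assume that $\omega_Y$ has degree zero on every component of $C$. Then $R\pi_*\O_Y=R$, the ring $R$ is Gorenstein, and $\pi^!R\cong\omega_Y\cong\O_Y$.
\end{lemma}

\begin{proof}
Lemma \ref{L:vanishing}, applied to $\omega_Y^{-1}$ and to $\O_Y$, gives $H^1(Y,\O_Y)=H^1(Y,\omega_Y)=0$. In particular $R\pi_*\O_Y=R$. By right exactness, $H^1$ vanishes on every quotient of a finite sum of copies of $\O_Y$ or of $\omega_Y$.

Let $F\subset Y$ be the subscheme defined by $\m\O_Y$. We compute Euler characteristics over $R/\m$. Since $H^1(\m\O_Y)=0$, we have $\chi(\O_F)=1$. For every nonempty closed subscheme $F'\subset F$ we have
$$\chi(\omega_Y|_{F'})=\chi(\O_{F'})=h^0(\O_{F'})\geq1.$$
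In particular $\omega_Y|_F$ has a nonzero section $s$. The image of $s\colon\O_F\to\omega_Y|_F$ is $\O_{F'}$ and its cokernel is $\omega_Y|_{F''}$, for closed subschemes $F',F''\subset F$ with $F'\neq\emptyset$. From $1=\chi(\O_{F'})+\chi(\O_{F''})$ we deduce that $F''$ is empty, so $s$ generates $\omega_Y|_F$.

Since $H^1(\m\omega_Y)=0$, the section $s$ lifts to $Y$. The lift vanishes at no closed point, so $\omega_Y\cong\O_Y$. By Grothendieck duality and the equality $R\pi_*\O_Y=R$, the dualizing complex of $R$ is a shift of $R\pi_*\omega_Y\cong R$. Hence $R$ is Gorenstein and $\pi^!R\cong\omega_Y$.
\end{proof}

\section{Decomposition of $K$-equivalences}\label{Sec:factor}

In this section we prove Theorem \ref{T:B}\eqref{T:B2} and deduce Theorem \ref{T:A}.

\begin{theorem}\label{T:factor}
Let $X$ and $X'$ be $K$-equivalent regular threefolds, with $X'$ quasi-projective over $B$. Then the birational map $X\dashrightarrow X'$ factors as
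$$X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_r\cong X',$$
where each $X_i$ is a regular threefold and each step is the flop of a flopping contraction whose exceptional locus is an irreducible curve.
\end{theorem}

\begin{proof}
Choose a line bundle $H'$ on $X'$ with sections $s_0,\dots,s_n$ defining an immersion $X'\to\PP^n_B$. By Lemma \ref{L:Keq}, the threefolds $X$ and $X'$ are isomorphic in codimension one. Since $X$ is regular, $H'$ and the $s_j$ extend to a line bundle $H$ on $X$ and sections of it. Their base ideal $\fb\subset\O_X$ defines a subspace of codimension at least two. We argue by induction on the nonnegative integer
$$
\mu(X)=\sum_{\operatorname{codim}\eta=2}\ord_\eta(\fb),
$$
which plays the role of Shokurov's difficulty.

Let $p,q$ be as in \eqref{E:roof}. On $W$, the sections $s_j$ generate both $q^*H'$ and $\fb\cdot p^*H$. Hence $\fb\O_W=\O_W(-F)$ for an effective Cartier divisor $F$, and
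\begin{equation}\label{E:fixed}
p^*H\cong q^*H'\otimes\O_W(F).
\end{equation}
The divisor $F$ is $p$-exceptional, and therefore $q$-exceptional.

\smallskip
\underline{Step I:} If $F=0$, then $X\cong X'$.

In this case the $s_j$ have no common zero on $X$. They define a morphism $\phi\colon X\to X'$ with $\phi\circ p=q$, which is proper and birational. A birational morphism of regular spaces is a local complete intersection of relative dimension zero. So the locus where $\phi$ is not \'etale is cut out locally by one Jacobian determinant. This locus has codimension at least two, hence it is empty. Thus $\phi$ is \'etale, proper and birational, so it is an isomorphism.

\smallskip
\underline{Step II:} If $F\neq0$, then there is an $H$-flopping contraction of an irreducible curve.

By Fact \ref{F:neg} applied to $-F$, the divisor $F$ is not $q$-nef. Let $\Gamma\subset W$ be a curve contracted by $q$ with $F\cdot\Gamma<0$. By \eqref{E:fixed} we have $p^*H\cdot\Gamma<0$, while $p^*K_X\cdot\Gamma=q^*K_{X'}\cdot\Gamma=0$. So $C=p(\Gamma)$ is a curve with
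$$H\cdot C<0\qquad\text{and}\qquad K_X\cdot C=0.$$
By Lemma \ref{L:contract} below, there is a proper morphism $\pi\colon X\to Z$ onto a normal threefold which contracts $C$ to a point $z$ and is an isomorphism elsewhere. This is an $H$-flopping contraction.

By Theorem \ref{T:flop}, its flop $X^+$ is regular and $K$-equivalent to $X$, and hence to $X'$. Let $H^+$ and $\fb^+$ be the corresponding line bundle and base ideal on $X^+$.

\smallskip
\underline{Step III:} $\mu(X^+)<\mu(X)$.

We may assume that $W$ also has a proper birational morphism $p^+$ to $X^+$. Write $\fb^+\O_W=\O_W(-F^+)$ and put $G=F-F^+$. Then $G$ is supported over $z$. By \eqref{E:fixed},
$$\O_W(-G)\cong p^*H^{-1}\otimes(p^+)^*H^+.$$
This line bundle is nef over $Z$, and it has positive degree on any curve that maps onto $C$. In particular $G\neq0$. By Fact \ref{F:neg}, the divisor $G$ is effective and its support is the whole fibre of $W\to Z$ over $z$. Hence
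\begin{equation}\label{E:drop}
\nu(\fb^+)\leq\nu(\fb)
\end{equation}
for every divisorial valuation $\nu$ over $X$, with strict inequality if the centre of $\nu$ on $Z$ is $z$.

By Lemma \ref{L:Keq}, the set $\mathcal V$ of divisorial valuations of discrepancy $1$ is the same for $X$ and $X^+$. By Fact \ref{F:disc},
$$\mu(X)=\sum_{\nu\in\mathcal V}\nu(\fb)\qquad\text{and}\qquad\mu(X^+)=\sum_{\nu\in\mathcal V}\nu(\fb^+).$$
The order of vanishing along $C$ belongs to $\mathcal V$, and \eqref{E:drop} is strict for it. This proves the inequality, and the theorem follows by induction.
\end{proof}

The contraction used in Step II comes from the following case of Artin's theorem.

\begin{fact}\label{F:Artin}(\cite[Thms.~3.1 and 6.2]{Art})
Let $V$ be an algebraic space of finite type over $B$. Let $E\subset V$ be an effective Cartier divisor which lies over a closed point of $B$ and is proper over $B$. If $\O_E(-E)$ is ample, then there is a proper surjective morphism $V\to Z_0$, onto an algebraic space of finite type over $B$, which maps $E$ to a closed point $z_0$ and induces an isomorphism $V\smallsetminus E\cong Z_0\smallsetminus\{z_0\}$.
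\end{fact}

Here one applies Artin's criterion to $E\to\Spec A$, where $A$ is the image of $\Gamma(B,\O_B)$ in $\Gamma(E,\O_E)$. His cohomological condition holds by Serre vanishing. His lifting condition holds because the elements of $A$ come from $B$.

\begin{lemma}\label{L:contract}
Let $X$ be a regular threefold and let $H$ be a line bundle on $X$. Suppose that $H$ has sections whose base ideal $\fb$ defines a subspace of codimension at least two. Let $C\subset X$ be a curve with $H\cdot C<0$. Then there is a proper morphism $X\to Z$ onto a normal threefold which contracts $C$ to a point and is an isomorphism elsewhere.
\end{lemma}

\begin{proof}
The curve $C$ lies in the base locus, so it is one of its components and lies over a closed point of $B$. Let $I$ be its ideal. For $N\gg0$, the ideal $J=\fb+I^N$ agrees with $\fb$ at the generic point of $C$. It defines a subspace $C_J$ supported on $C$, on which $H^{-1}$ is ample.

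Let $\wt X\to X$ be the blow-up of $J$, with exceptional divisor $E$. The line bundle $M=\O_E(-E)$ is relatively ample for $E\to C_J$, so $M\otimes H^{-a}$ is ample on $E$ for $a\gg0$. The given sections of $H$ induce sections of $M\otimes H$, which generate it over the generic point of $C$. Hence $M\otimes H$ has nonnegative degree on the curves of $E$ that dominate $C$. It has positive degree on the other curves, so it is nef. Therefore
$$M^{a+1}\cong(M\otimes H^{-a})\otimes(M\otimes H)^a$$
is ample. Let $\wt X\to Z_0$ be the contraction of $E$ given by Fact \ref{F:Artin}. The space $Z_0$ is separated, being the image of a separated space under a proper surjection.

The image of $\wt X$ in $X\times_BZ_0$ is proper, birational and quasi-finite over the normal space $X$. Hence it is the graph of a proper morphism $X\to Z_0$. We let $X\to Z\to Z_0$ be its Stein factorization.
\end{proof}

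\begin{corollary}\label{C:DK}
Under the assumptions of Theorem \ref{T:factor}, there is a $\Gamma(X,\O_X)$-linear equivalence $\Db(X)\cong\Db(X')$.
\end{corollary}

\begin{proof}
Compose the equivalences given by Theorem \ref{T:flop} for the flops in Theorem \ref{T:factor}.
\end{proof}

\section{Applications}\label{Sec:appl}

\subsection{Crepant resolutions}

We first prove Theorem \ref{T:C}. We need the following results, which hold in any characteristic.

\begin{fact}\label{F:IW}(\cite{IR}, \cite{IW1}, \cite[Cor.~5.9]{IW2})
Let $R$ be a normal Gorenstein domain whose maximal ideals all have height three. Then all NCCRs of $R$ are derived equivalent. If $R$ has an NCCR, then it has one of the form $\End_R(R\oplus N)$.
\end{fact}

\begin{corollary}\label{C:VdB}
Let $R$ be as in Fact \ref{F:IW}, and of finite type over $B$. If $R$ has an NCCR, then it has a projective crepant resolution. If $R$ has a projective crepant resolution, then all its crepant resolutions and all its NCCRs are derived equivalent.
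\end{corollary}

\begin{proof}
Suppose that $R$ has an NCCR. By Fact \ref{F:IW} and Theorem \ref{T:blowup}, it has a projective crepant resolution which is derived equivalent to every NCCR. Any two crepant resolutions are $K$-equivalent, and a projective one is quasi-projective over $B$. So, by Corollary \ref{C:DK}, every crepant resolution is derived equivalent to every projective one.
\end{proof}

\subsection{Minimal models}

\begin{corollary}\label{C:minimal}
Let $X$ and $X'$ be regular threefolds which are projective over $B$ and birational over $B$. If $K_X$ and $K_{X'}$ are nef over $B$, then there is a $B$-linear equivalence $\Db(X)\cong\Db(X')$. If they are also flat over $B$, then $\Perf(X_b)\cong\Perf(X'_b)$ for every $b\in B$.
\end{corollary}

\begin{proof}
By Lemma \ref{L:Keq}, applied to the normalized graph of the birational map, $X$ and $X'$ are $K$-equivalent. The first statement now follows from Corollary \ref{C:DK}, and the second follows from the first by base change.
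\end{proof}

\subsection{Hodge numbers}

For $X$ smooth and proper over a field $k$, put $h^{a,b}(X)=\dim_kH^b(X,\Omega^a_X)$.

\begin{corollary}\label{C:Hodge}
Let $X$ and $X'$ be $K$-equivalent smooth projective threefolds over an algebraically closed field $k$. Then $h^{a,b}(X)=h^{a,b}(X')$ for all $a,b$.
\end{corollary}

\begin{proof}
By Serre duality it is enough to treat $a=0$ and $a=1$. The intermediate models of Theorem \ref{T:factor} are smooth and proper over $k$. So it suffices to show that, for one flop,
$$R\pi_*\Omega^a_X\cong R\pi^+_*\Omega^a_{X^+}\qquad\text{for }a=0,1.$$
For $a=0$ this is Theorem \ref{T:flop}\eqref{T:flop2}. For $a=1$ we use the notation of the proof of Theorem \ref{T:flop}, and let $j\colon U\to Z$ be the inclusion.

The complex $R\pi_*\Omega^1_X$ lives in degrees $0$ and $1$. Since $X\smallsetminus U$ has codimension two, restriction to $U$ identifies $\pi_*\Omega^1_X$ with $j_*\Omega^1_U$, and it identifies $R^1\pi_*\Omega^1_X$ with a subsheaf $\mathcal Q\subset R^1j_*\Omega^1_U$. Hence there is an exact triangle
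$$
R\pi_*\Omega^1_X\to\tau_{\leq1}Rj_*\Omega^1_U\to(R^1j_*\Omega^1_U/\mathcal Q)[-1].
$$
The same holds for $X^+$, with a subsheaf $\mathcal Q^+$. It remains to prove that $\mathcal Q=\mathcal Q^+$. This means that $H^1(Y,\Omega^1_Y)$ and $H^1(Y^+,\Omega^1_{Y^+})$ have the same image in $H^1(U',\Omega^1_{U'})$.

For a smooth separated $k$-scheme $V$ of finite type, the Hochschild homology of $\Perf(V)$ is the abutment of a spectral sequence
$$E_2^{s,-t}=H^s(V,\Omega^t_V)\Longrightarrow\HH_{t-s}(V),$$
which is compatible with restriction to open subsets (see \cite{Kel}). Let $F^\bullet$ be the resulting filtration of $\HH_0(V)$. No differential reaches the columns $s=0,1$. Hence
$$F^0/F^1\subset H^0(V,\O_V)\qquad\text{and}\qquad F^1/F^2\subset H^1(V,\Omega^1_V).$$
For $V=Y$ the other columns vanish, so $F^1\HH_0(Y)=H^1(Y,\Omega^1_Y)$.

Let $I\subset\HH_0(U')$ be the image of $\HH_0(Y)$. Since $H^0(Y,\O_Y)\to H^0(U',\O_{U'})$ is injective, $I\cap F^1$ is the image of $F^1\HH_0(Y)$. So the image of $H^1(Y,\Omega^1_Y)$ in $H^1(U',\Omega^1_{U'})$ is the image of $I\cap F^1$ in $F^1/F^2$. The same description holds for $Y^+$. Finally, the equivalence \eqref{E:Theta} commutes with restriction to $U'$, so $I$ is also the image of $\HH_0(Y^+)$. Therefore $\mathcal Q=\mathcal Q^+$.
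\end{proof}

\end{document}
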